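\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[vlined,linesnumbered,ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1~~}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\OPT}{{\tt OPT}}
\newcommand{\TV}{{\tt TV}}
\newcommand{\cost}{{\tt cost}}
\newcommand{\gain}{{\tt gain}}
\newcommand{\diag}{{\tt diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\Large\bf A true $O(\log^{3/4}n)$-approximation for {\sc Balanced Separator}\\ in almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The algorithms of [Sherman, FOCS 2009] and [Kolmogorov, 2023] give an $O(\sqrt{(\log n)/\varepsilon})$-pseudoapproximation for {\sc $c$-Balanced Separator} with $\tilde O(n^\varepsilon)$ maxflows. The cut they return is less balanced than the cut it is compared with. When no balance may be lost, the best published ratio is $O(\log n)$ [R\"acke, STOC 2008].

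We show that for $\varepsilon\le 1/\sqrt{\log n}$ the same tradeoff holds with no loss of balance: for every fixed $c<\frac12$, a true $O(\sqrt{(\log n)/\varepsilon})$-approximation can be computed in time $\tilde O(mn^\varepsilon)$. This gives ratio $O(\log^{3/4}n)$ in time $m\cdot2^{O(\sqrt{\log n})}$, and ratio $o(\log n)$ in near-linear time.

If balance $c-\theta$ is acceptable, the same algorithm achieves ratio $O(\sqrt{\log n\log(1/\theta)})$ in time $m\cdot((\log n)/\theta)^{O(1)}$.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a connected undirected graph with $n$ nodes, $m$ edges and positive integer weights $c_e\le n^{O(1)}$. Write $\partial(S)$ for the total weight of the edges leaving $S\subseteq V$. For a constant $c\in(0,\frac12)$, set $S$ is {\em $c$-balanced} if $cn\le|S|\le(1-c)n$. The {\sc $c$-Balanced Separator} problem asks for a $c$-balanced set minimizing $\partial(S)$; we denote the minimum by $\OPT$. A {\em pseudoapproximation} competes with $\OPT$ but may return a set that is only $c'$-balanced for a constant $c'<c$. A {\em true} approximation must return a $c$-balanced set.

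Most of the literature concerns pseudoapproximations. Leighton and Rao~\cite{LR} obtained ratio $O(\log n)$, and Arora, Rao and Vazirani~\cite{ARV} obtained $O(\sqrt{\log n})$. Faster algorithms followed~\cite{AHK,KRV,OSVV,AK}, leading to Sherman's ratio $O(\sqrt{(\log n)/\varepsilon})$ with $\tilde O(n^\varepsilon)$ maxflows~\cite{Sherman09}. Kolmogorov~\cite{Kol} simplified this algorithm and showed that it can be run on $O(n^\varepsilon)$ processors in the time of polylogarithmically many maxflows. The same tradeoff has since been extended to directed graphs~\cite{LTW}, to vertex separators~\cite{KSJ}, and to sparsest cut oracles with balance guarantees~\cite{HMR2}.

Known true approximations have worse ratios. Feige and Krauthgamer~\cite{FK} gave ratio $O(\log^{3/2}n)$, and R\"acke~\cite{Racke} gave $O(\log n)$ by dynamic programming on a distribution of trees. To our knowledge the latter is still the best published ratio at any polynomial runtime. Fast constructions of a single tree have quality $O(\log^2n\log\log n)$ in near-linear time~\cite{HMR1}, and $O(\log^{3/2}n\log\log n)$ in time $\tilde O(m+n^{1+\varepsilon})$ for constant $\varepsilon$~\cite{HMR2}. Trees that represent all cuts cannot have quality $o(\log n)$~\cite{Haj}.

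\myparagraph{Our contributions} We prove the following.

\begin{theorem}\label{th:main}
Fix $c\in(0,\frac12)$. There are randomized algorithms that w.h.p.\ return
\begin{itemize}
\item[\rm(a)] a $c$-balanced set of cost $O(\sqrt{(\log n)/\varepsilon})\cdot\OPT$ in expected time $\tilde O(mn^\varepsilon)$, for any given $\varepsilon\in[1/\log n,\,1/\sqrt{\log n}]$;
\item[\rm(b)] a $(c-\theta)$-balanced set of cost $O(\sqrt{\log n\log(1/\theta)})\cdot\OPT$ in expected time $m\cdot((\log n)/\theta)^{O(1)}$, for any given $\theta\in[1/n,\,c/2]$.
\end{itemize}
\end{theorem}

Part (a) removes the prefix ``pseudo'' from the tradeoff of~\cite{Sherman09,Kol} in the stated range of $\varepsilon$. Taking $\varepsilon=1/\sqrt{\log n}$ gives a true $O(\log^{3/4}n)$-approximation in time $m\cdot2^{O(\sqrt{\log n})}$. Taking $\varepsilon=\log\log n/\log n$ gives a true $O(\log n/\sqrt{\log\log n})$-approximation in time $\tilde O(m)$. Part (b) with constant $\theta$ gives an $O(\sqrt{\log n})$-pseudoapproximation in time $\tilde O(m)$. This meets the time bound of~\cite{Kol} with one processor in place of $n^\varepsilon$.

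The result falls short of a true $O(\sqrt{\log n})$-approximation, which we can neither achieve nor rule out. It also does not cover exact bisection ($c=\frac12$), since we use the slack between $cn$ and $(1-c)n$.

The proof first reduces the problem, at a constant factor loss, to finding a cheap set of a prescribed and possibly very small size $k$. We solve that problem with the Matrix Multiplicative Weights method (MW). Given the current vectors, the oracle attempts three steps, where $g$ is a parameter.
\begin{enumerate}
\item It moves the vectors slightly so that their total variation on the edges is small. This loses a factor $\sqrt{\log n}$ and replaces the chaining algorithms of~\cite{Sherman09,Kol}.
\item It runs a diffusion in a reweighted graph to find sets of size $e^{O(g)}k$, at a further factor $\sqrt{(\log n)/g}$.
\item It cuts these sets down to size $\frac32k$ with Gaussian caps, at a further factor $\sqrt g$.
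\end{enumerate}
The losses in steps 2 and 3 add rather than multiply, and they are equal at $g=\sqrt{\log n}$. Whenever a step fails, we extract a violated inequality of small width.

\myparagraph{Other related work} Step 3 is the orthogonal separator of Chlamtac, Makarychev and Makarychev~\cite{CMM}, as used by Bansal et al.~\cite{BFK} for their polynomial-time $O(\sqrt{\log n\log(n/k)})$-approximation for small sets. Step 2 is an $\ell_{1+\beta}$ version of the random walk argument of Arora, Barak and Steurer~\cite{ABS} (see also~\cite{KL,OT}), implemented with the Count-Min sketch~\cite{CM}. Step 1 uses a discrete relative of the bouncy particle sampler~\cite{BVD}, analyzed by time reversal as in Lyons and Zheng~\cite{LZ}. Feeding violated path inequalities directly to MW follows~\cite{Kol,LTW}. The minimum cut step in our reduction is in the spirit of Andersen and Lang~\cite{AL}.

\section{Background: Arora-Kale framework}
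We work with real arithmetic and assume that $n$ exceeds a constant depending on $c$. Logarithmic factors and ``w.h.p.'' always refer to the original $n$; smaller instances are padded when needed. Given a parameter $g$, we write $\hat O(t)$ for $t\cdot e^{O(g)}\log^{O(1)}n$ and $\hat\Omega(t)$ for $t/\hat O(1)$.

\subsection{Flows and linear systems}
For a rooted tree whose leaves are the nodes of a graph, let $V_a$ be the set of leaves below tree edge $a$, and give $a$ the weight $c_a=\partial(V_a)$.

\begin{theorem}[\cite{RST,Peng}]\label{th:peng}
For a connected graph with polynomially bounded weights, the following can be computed w.h.p.

{\rm(a)} In time $\tilde O(m)$, a tree $H$ as above of depth at most $P=\log^{O(1)}n$, such that every set $S$ of leaves can be extended by inner nodes to a set that cuts tree edges of total weight at most $P\,\partial(S)$.

{\rm(b)} In time $\tilde O(m\delta^{-3})$, a $(1+\delta)$-approximate minimum $s$-$t$ cut, or a flow meeting given demands with congestion within a factor $1+\delta$ of the optimum.
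\end{theorem}

We may assume that every inner node of $H$ has at least two children. We also use the solver of Spielman and Teng~\cite{ST}. For a positive definite, diagonally dominant matrix with $O(m)$ nonzeros and any constant $C$, it provides a symmetric linear operator that approximates the inverse with relative error $n^{-C}$ and is applied in time $\tilde O(m)$.

\subsection{Matrix multiplicative weights algorithm}
Our main task is the following small set problem.

\begin{theorem}\label{th:small}
Fix $\xi\in(0,\frac12]$. We are given an induced subgraph of $G$ with $n'$ nodes, numbers $k\in[1,n]$ and $\alpha\in[1,n^{O(1)}]$, and an integer $g\in[1,\lceil\ln n\rceil]$. Assume that $n'\le e^gk$ or $g\ge\ln\ln n$, and put
$$
\kappa=\begin{cases}\sqrt{g\log n}&\text{if }n'\le e^gk,\\ \sqrt{g\log n}+(\log n)/\sqrt g&\text{otherwise.}\end{cases}
$$
Call $U$ a {\em target} if $\xi k\le|U|\le k$ and $\partial(U)\le\alpha$, with cuts measured in the subgraph. In expected time $\hat O(m)$ we can w.h.p.\ either conclude correctly that there is no target, or find a set $W$ with
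\begin{equation}\label{eq:W}
\hat\Omega(k)\le|W|\le\tfrac32k,\qquad\partial(W)\le O(\kappa)\cdot\tfrac\alpha k|W|.
\end{equation}
\end{theorem}

Except in Section~\ref{sec:final}, $G=(V,E)$ now denotes the given subgraph, with weights scaled so that $\alpha=k$. Add a node $o$ joined to every node of $V$ by an edge of weight 1, and compute the tree $H$ for this augmented graph. All its edges have $c_a\ge1$. The symbols $E$ and $\partial$ do not include the new edges.

Matrices are indexed by the tree nodes other than $o$; coordinate $o$ is fixed to zero. Let $L_{xy}$ be the Laplacian of the pair $\{x,y\}$ and $L_G$ the Laplacian of $G$. Let $I_S$ be the diagonal indicator matrix of $S$, and put $I=I_V$ and $N=\sum_ac_aL_a\succ0$.

Suppose a nonnegatively weighted graph on the leaves has weight at most $\rho c_a$ across each $V_a$. Cauchy-Schwarz along tree paths shows that its Laplacian is at most $2P\rho N$. In particular,
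\begin{equation}\label{eq:N}
L_G+I\preceq2PN,\qquad L_{xy}\preceq2PN\quad\text{for all leaves }x,y.
\end{equation}
A target $U$ satisfies $\partial(U)\le|U|/\xi$. Hence its indicator extends to a 0/1 vector $y_U$ on the tree with $y_U^TNy_U\le P'|U|$, where $P'=P(1+1/\xi)$.

The oracle receives a matrix $X\succeq0$ with $N\bullet X=1$. Let $v_x$ be its Gram vectors, with $v_o=0$, and let $d(x,y)=\|v_x-v_y\|^2$. Matrix $X$ is available only through sketches. The first sketch consists of vectors $\tilde v_x\in\R^D$, where $D=O(\log n)$ and $\tilde v_o=0$, such that
\begin{equation}\label{eq:sketch}
\ell_{xy}:=\|\tilde v_x-\tilde v_y\|^2\ \le\ d(x,y)\ \le\ 2\ell_{xy}\qquad\text{for all tree nodes }x,y.
\end{equation}
The second gives any $d(x,y)$, with a prescribed relative error $\log^{-O(1)}n$, in time $\tilde O(1)$.

\begin{definition}
A {\em feedback matrix} for $X$ is a symmetric matrix $A$ that can be applied in time $\hat O(m)$ and satisfies
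$$
y_U^TAy_U\le0\ \text{ for all targets }U,\qquad A\bullet X\ge\hat\Omega(1),\qquad\pm A\preceq\hat O(1)N.
$$
We call $A$ {\em valid} if it has the first property.
\end{definition}

By~\eqref{eq:N}, the third property holds for any matrix on $V$ of norm $\hat O(1)$. The next statement is a direct application of~\cite{AK}; see Appendix~\ref{app:MW}.

\begin{proposition}\label{prop:MW}
Suppose an oracle w.h.p.\ returns, in expected time $\hat O(m)$, either a feedback matrix or a set satisfying~\eqref{eq:W}. Then Theorem~\ref{th:small} holds.
\end{proposition}

\section{Our algorithm}
Sections~\ref{sec:scale}--\ref{sec:caps} implement the oracle, and Section~\ref{sec:final} derives Theorem~\ref{th:main}. Put $\eta=10^{-3}$. For a map $F$ on a set $B$, write $\TV_B(F)=\sum c_{xy}\|F_x-F_y\|$, where the sum is over the edges inside $B$.

\subsection{Selecting a scale and smoothing}\label{sec:scale}
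The following result is proved in Section~\ref{sec:smooth}.

\begin{theorem}\label{th:smooth}
Let $B^+\subseteq V$, $s>0$ and $1\le J\le O(n)$ satisfy $\|\tilde v_x\|\le s$ on $B^+$, $\sum_{e\subseteq B^+}c_e\ell_e\le Js^2$ and $Js^2\ge\log^{-O(1)}n$. In expected time $\tilde O(m)$ we can w.h.p.\ find either a feedback matrix or a map $F$ from $B^+$ to the unit ball of $\R^D$ such that
$$
\|F_x-\tilde v_x/s\|\le\eta\quad\forall x\in B^+,\qquad\TV_{B^+}(F)=O(J\sqrt{\log n}).
$$
\end{theorem}

\begin{lemma}\label{lem:B}
The oracle can find either a feedback matrix, or a number $s$, a set $B\subseteq V$ and a map $F$ from $B$ to the unit ball such that
\begin{itemize}
\item[\rm(i)] $s^2|B|\ge\log^{-O(1)}n$ and $|B|=\Omega(k/\log n)$;
\item[\rm(ii)] $s^2/256\le\|v_x\|^2\le2s^2$ and $\|F_x-\tilde v_x/s\|\le\eta$ for all $x\in B$;
\item[\rm(iii)] $\partial(B)+\TV_B(F)=O(\sqrt{\log n})\,|B|$.
\end{itemize}
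\end{lemma}
\begin{proof}
Let $T=\sum_{x\in V}\|\tilde v_x\|^2$, so that $T\le I\bullet X\le2T$. Let $V_0=\{x\in V:\|\tilde v_x\|^2>4T/(\xi k)\}$. We check three easy cases in order.
\begin{itemize}
\item If $T\le1/(4P')$, return $A=N-P'I$. Then $A\bullet X\ge\frac12$.
\item If $\sum_{e\in E}c_e\ell_e\ge4T/\xi$, return $A=L_G-I/\xi$. Then $A\bullet X\ge2T/\xi$.
\item If $\sum_{x\in V_0}\|\tilde v_x\|^2\ge T/2$, return $A=I_{V_0}-\frac{|V_0|}{\xi k}I$. Then $A\bullet X\ge T/4$ and $\|A\|\le1$.
\end{itemize}
Each of these matrices is valid by the definition of a target, so each is a feedback matrix.

Otherwise, for each integer power of two $s$ define
$$
B_s^-=\{x\in V:s/4<\|\tilde v_x\|\le s/2\},\qquad B_s^+=\{x\in V:s/16<\|\tilde v_x\|\le s\}.
$$
Let $Y_s$ be the sum of $c_e\ell_e$ over the edges touching $B_s^+$. An edge touches at most eight of these sets, so $\sum_sY_s\le32T/\xi$. The nodes with $T/(4n)\le\|\tilde v_x\|^2\le4T/(\xi k)$ contribute at least $T/4$ to $T$. They lie in $O(\log n)$ sets $B_s^-$, all with $s^2=O(T/k)$, and $\sum s^2|B_s^-|\ge T$ over these scales. Hence one of these scales satisfies
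$$
s^2|B_s^-|=\Omega(T/\log n),\qquad Y_s\le Js^2\quad\text{for }J=128|B_s^-|/\xi.
$$

Apply Theorem~\ref{th:smooth} to $B_s^+$. If it returns $F$, draw $t_1\in[\frac18,\frac3{16}]$ and $t_2\in[\frac58,\frac34]$ uniformly and put $B=\{x\in B_s^+:t_1<\|F_x\|<t_2\}$. Then $B_s^-\subseteq B\subseteq B^+_s$, which gives (i) and (ii). The edges inside $B_s^+$ that leave $B$ have expected weight at most $24\,\TV_{B_s^+}(F)$, and we redraw until their weight is at most twice this. Every edge from $B$ to $V\setminus B_s^+$ has $\ell_e\ge(s/20)^2$, so such edges weigh at most $400J$ in total. This gives (iii).
\end{proof}

For an edge $xy$ inside $B$ let $\nu_{xy}=\|F_x-F_y\|+1/\sum_{e\in E}c_e$. For $x\in B$ let
$$
\omega_x=\sum_{y\in B}c_{xy}\nu_{xy}+\sum_{y\in V\setminus B}c_{xy}.
$$
By (iii), $\omega(B)\le\Lambda|B|$ with $\Lambda=\Theta(\sqrt{\log n})$. For $U\subseteq B$ define $\cost(U)=\partial_B(U)+\sqrt g\,\omega(U)$, where $\partial_B$ counts only edges inside $B$.

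\begin{definition}
A {\em local family} is a list of sets $U_i\subseteq B$ of size at most $e^{O(g)}k$ such that every node lies in $\hat O(1)$ of them, their total size $\Sigma$ is at least $\hat\Omega(|B|)$, and $\sum_i\cost(U_i)=O(\kappa)\Sigma$.
\end{definition}

If $n'\le e^gk$, then the single set $B$ is a local family. The next subsection treats the other case.

\subsection{Procedure {\tt Localize}}\label{sec:loc}
Here $g\ge\ln\ln n$, so polylogarithmic factors are $e^{O(g)}$. Define matrices on $B$ by
$$
\mathcal L=\frac{\eta^2}{2\Lambda}\Big(\sum_{e\subseteq B}\frac{c_e}{\nu_e}L_e+\diag(\omega)\Big),\qquad Q=(I_B+\mathcal L)^{-1}.
$$
Matrix $Q$ is symmetric and entrywise nonnegative, with row sums at most 1 and eigenvalues in $(0,1]$. We apply it using the solver of~\cite{ST}.

\begin{lemma}\label{lem:Q}
$Q^g\bullet X\ge2^{-g}\,I_B\bullet X$.
\end{lemma}
\begin{proof}
View $F$ as a $|B|\times D$ matrix. Then $\mathcal L\bullet FF^T\le\eta^2|B|$. We have $0\preceq I_B-Q\preceq I_B$ and $I_B-Q\preceq\mathcal L$. In the seminorm defined by $I_B-Q$, both $F$ and $F-\tilde v/s$ therefore have length at most $\eta\sqrt{|B|}$. Also, $I_B-Q$ is a nonnegative combination of matrices $L_{xy}$ and $L_{xo}$. Thus~\eqref{eq:sketch} gives
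$$
(I_B-Q)\bullet X\le8\eta^2s^2|B|\le\tfrac12I_B\bullet X.
$$
The claim follows from Jensen's inequality in an eigenbasis of $Q$.
\end{proof}

A small set cannot retain this much mass under $Q^g$ unless $Q^g$ has large entries. We now show how to find such entries in many columns at once. Let $U^j_{z,h}=\{x\in B:Q^j_{xz}>h\}$, and note that $|U^j_{z,h}|\le1/h$.

\begin{lemma}\label{lem:heavy}
Let $j\le g$, $h\in[n^{-O(1)},1]$ and $Y\ge\log n$. Include each node of $B$ in a set $Z$ independently with probability $q=\min\{1,hY\}$. In time $\tilde O(Ym)$ we can w.h.p.\ compute, for all $z\in Z$, sets $\hat U_z$ with $U^j_{z,h}\subseteq\hat U_z\subseteq U^j_{z,h/2}$. W.h.p.\ every node lies in $O(Y)$ of them.
\end{lemma}
\begin{proof}
By the Chernoff bound, w.h.p.\ $\sum_{z\in Z}\min\{Q^j_{xz},h\}=O(Yh)$ for all $x$. This implies the last claim.

Hash $Z$ at random into $O(Y)$ buckets. For each bucket and each bit position, split the bucket according to that bit of the node's name, and apply $Q^j$ to the indicators of both halves. For each bucket, node $x$ records a candidate name by taking the heavier half in every position. Repeat this with $O(\log n)$ independent hash functions. Node $x$ joins $\hat U_z$ if $z\in Z$ is one of its candidates and the bucket of $z$ has value above $0.9h$ at $x$ in every repetition.

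Fix $x$ and $z\in Z$. By Markov's inequality for the truncated entries, the other members of the bucket of $z$ contribute less than $h/4$ at $x$ with probability at least $0.9$. W.h.p.\ this happens in some repetition. If $Q^j_{xz}>h$, then $z$ is a candidate in that repetition, and it passes all tests. If $Q^j_{xz}\le h/2$, then $z$ fails the test in that repetition. These comparisons leave room for the error of the solver.
\end{proof}

Set $\tau=2^{-g}/(16k)$, $\mathcal H=\{\tau,2\tau,4\tau,\ldots\}\cap(0,1]$ and $\beta=g/\lceil\ln n\rceil$. For $U\subseteq B$ let $\gain(U)=\Gamma|U|-\cost(U)$. The constants in $\Gamma=\Theta(\Lambda(\beta^{-1/2}+\sqrt g))=O(\kappa)$ and in $Y=e^{O(g)}$ are chosen below, and $C$ is a sufficiently large constant.

\begin{algorithm}[H]
\DontPrintSemicolon
apply Lemma~\ref{lem:heavy} for all $j\in\{1,\ldots,g\}$ and $h\in\mathcal H$, with $q=q_h$\;
let $r_h(x)$ be the number of sets $\hat U_z$ containing $x$ for the pair $(g,h)$\;
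put $\hat\mu_x=\sum_{h\in\mathcal H,\,h\ge4\tau}\big(2h\,r_h(x)/q_h+C(\log n)/Y\big)$\;
if $\hat\mu(B)\le2^{-g-11}|B|$ then return $A=Q^g-4\tau kI_B-\diag(\hat\mu)$\;
for each $(j,h)$ choose sets $U_z\subseteq\hat U_z$ that approximately maximize $\sum_z\gain(U_z)$\;
return the family with the largest total gain
\caption{{\tt Localize}.}
\end{algorithm}

\begin{lemma}\label{lem:loc}
W.h.p.\ {\tt Localize} returns a feedback matrix or a local family, in time $\hat O(m)$.
\end{lemma}
\begin{proof}
Let $n_h(x)=|\{z:Q^g_{xz}>h\}|$. W.h.p.
$$
\tfrac12q_hn_h(x)-O(\log n)\le r_h(x)\le2q_hn_{h/2}(x)+O(\log n),
$$
and the additive terms are not needed when $q_h=1$. Summing over $h\ge4\tau$ gives
\begin{equation}\label{eq:mu}
\sum_z(Q^g_{xz}-4\tau)_+\ \le\ \hat\mu_x\ \le\ 16\!\!\sum_{z:\,Q^g_{xz}>2\tau}\!\!Q^g_{xz}+O\big((\log^2n)/Y\big).
\end{equation}

\myparagraph{Termination at line 4.} The left inequality in~\eqref{eq:mu} and the bound $|U|\le k$ show that $A$ is valid. The right inequality gives $\|A\|=O(1)$ for large $Y$. Each of the two subtracted matrices contributes at most $\frac142^{-g}I_B\bullet X$ to $A\bullet X$. By Lemma~\ref{lem:Q}, $A\bullet X\ge2^{-g-1}I_B\bullet X=\hat\Omega(1)$. When $Q$ is replaced by the solver, we subtract a further polynomially small multiple of $I_B$ to preserve validity.

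\myparagraph{Existence of good level sets.} Suppose line 4 does not return. For large $Y$, \eqref{eq:mu} shows that the entries of $Q^g$ exceeding $2\tau$ sum to at least $2^{-g-16}|B|$. Define a convex function $\psi$ by $\psi(0)=0$ and $\psi'(p)=(p^\beta-\tau^\beta)_+$, and let $\Phi_j=\sum_{x,z}\psi(Q^j_{xz})$. For $p\ge2\tau$ we have
$$
\psi(p)/p\ge\psi(2\tau)/(2\tau)=\Omega(\beta\tau^\beta)=e^{-O(g)}.
$$
Hence $\Phi_g\ge e^{-O(g)}|B|$, while $\Phi_0\le|B|$.

Let $p^z$ be column $z$ of $Q^j$. The same column of $Q^{j-1}$ is $p^z+\mathcal Lp^z$. By convexity, $\Phi_{j-1}-\Phi_j\ge\frac{\eta^2}{2\Lambda}(\mathcal E_1+\mathcal E_2)$, where
$$
\mathcal E_1=\sum_z\sum_{xy\subseteq B}\frac{c_{xy}}{\nu_{xy}}(p^z_x-p^z_y)\big(\psi'(p^z_x)-\psi'(p^z_y)\big),\qquad
\mathcal E_2=\sum_z\sum_x\omega_x\,p^z_x\psi'(p^z_x).
$$
Both terms are nonnegative, so $\Phi_j$ is nonincreasing. It drops by a factor $e^{O(g)}$ in $g$ steps, so some $j$ has $\Phi_{j-1}=O(\Phi_j)$. Fix this $j$. Then $\mathcal E_1+\mathcal E_2=O(\Lambda)\Phi_j$.

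We claim that for $a\ge b\ge0$,
\begin{equation}\label{eq:psi}
(\psi(a)-\psi(b))^2\le(a-b)(\psi'(a)-\psi'(b))\cdot a\psi'(a)/\beta.
\end{equation}
This is trivial if $a\le\tau$. Otherwise put $b'=\max\{b,\tau\}$ and combine the three inequalities
$$
\psi(a)-\psi(b)\le(a-b')\psi'(a),\qquad\psi'(a)-\psi'(b)\ge(a-b')\beta a^{\beta-1},\qquad\psi'(a)\le a^\beta.
$$
By~\eqref{eq:psi} and Cauchy-Schwarz, $\sum_z\TV_B(\psi(p^z))\le\sqrt{\mathcal E_1\mathcal E_2/\beta}$. Since $\psi(p)\le p\psi'(p)$, we also have $\sum_{z,x}\omega_x\psi(p^z_x)\le\mathcal E_2$. Integrating over level sets, and choosing the constant in $\Gamma$, we obtain
$$
\int_\tau^1\psi'(h)\sum_z\cost(U^j_{z,h})\,dh\le\tfrac12\Gamma\Phi_j,\qquad\int_\tau^1\psi'(h)\sum_z|U^j_{z,h}|\,dh=\Phi_j.
$$
Let $\gamma_z(h)\in[0,\Gamma/h]$ be the largest gain of a subset of $U^j_{z,h}$. It is nonincreasing in $h$, and $\psi'\le1$ on $[0,1]$. Therefore $\sum_{h\in\mathcal H}h\sum_z\gamma_z(h)\ge\frac12\Gamma\Phi_j$. So some $h\in\mathcal H$ has $h\sum_z\gamma_z(h)\ge\Gamma|B|/Y_0$, where $Y_0=e^{O(g)}$ does not depend on $Y$.

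\myparagraph{Finding the sets.} For this pair $(j,h)$, the quantity $\sum_{z\in Z}h\gamma_z(h)/\Gamma$ is a sum of independent variables in $[0,1]$, with mean at least $q_h|B|/Y_0$. If $q_h=1$, it is deterministic. Otherwise its mean is at least $\tau Y|B|/Y_0$, which exceeds $C\log n$ for large $Y$ by Lemma~\ref{lem:B}(i). Since $q_h\ge h$, w.h.p.\ $\sum_{z\in Z}\gamma_z(h)\ge\Gamma|B|/(2Y_0)$.

Line 5 is a minimum cut problem. Take disjoint copies of the graphs $G[\hat U_z]$. In copy $z$, join $x$ to the source with weight $\Gamma$, and to the sink with weight $\sqrt g\,\omega_x+\sum_{y\in B\setminus\hat U_z}c_{xy}$. The cut with source side $(U_z)_z$ has value $\Gamma\sum_z|\hat U_z|-\sum_z\gain(U_z)$, and $\sum_z|\hat U_z|=O(Y|B|)$. Theorem~\ref{th:peng}(b) with $\delta=1/O(YY_0)$ thus gives total gain at least $\Gamma|B|/(4Y_0)$. It follows that $\Sigma\ge|B|/(4Y_0)$ and $\sum_z\cost(U_z)\le\Gamma\Sigma$. Each set has size at most $2/\tau=e^{O(g)}k$, and each node lies in $O(Y)$ sets.
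\end{proof}

\subsection{Gaussian caps}\label{sec:caps}
\begin{lemma}\label{lem:caps}
Given a local family, in time $\hat O(m)$ we can w.h.p.\ find a feedback matrix or a set satisfying~\eqref{eq:W}.
\end{lemma}
\begin{proof}
Let $\varrho=e^{O(g)}$ be such that $|U_i|\le\varrho k$ for all $i$. Balls are taken inside a set $U_i$, with respect to the distance $\|F_x-F_y\|$. Call a pair $(i,x)$ with $x\in U_i$ {\em light} if the ball of radius $\frac1{400}$ around $x$ has at most $1.2k$ nodes.

Sample $O(\varrho\log n)$ centers in each $U_i$. Let $\mathcal C$ be the list of balls of radius $\frac1{200}$ around the centers that have more than $1.2k$ nodes. W.h.p.\ these balls cover all pairs that are not light.

For $S\in\mathcal C$, the matrix $A_S=\mathbf 1_S\mathbf 1_S^T/|S|-\frac56I_S$ is valid, because a target has at most $\frac56|S|$ nodes. By Lemma~\ref{lem:B}(ii), $d\le2(0.012s)^2$ on $S$. Hence
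$$
A_S\bullet X=\tfrac16I_S\bullet X-\frac1{|S|}\sum_{\{x,y\}\subseteq S}d(x,y)\ge\big(\tfrac1{1536}-0.012^2\big)s^2|S|=\Omega(s^2|S|).
$$
If $\sum_{S\in\mathcal C}|S|\ge\Sigma/2$, then $\sum_{S\in\mathcal C}A_S$ is a feedback matrix; its norm is $\hat O(1)$ because every node lies in $\hat O(1)$ balls. So assume that at least $\Sigma/2$ pairs are light.

The unit vectors $\hat F_x=(F_x/2,\sqrt{1-\|F_x\|^2/4})$ satisfy $\frac12\|F_x-F_y\|\le\|\hat F_x-\hat F_y\|\le\|F_x-F_y\|$. Draw a standard Gaussian vector $u$, and say that $x$ is {\em in the cap} if $\ip{\hat F_x}u\ge t$, where $t\ge1$. This has probability $p=\bar\Phi(t)$, where $\bar\Phi$ is the Gaussian tail. We need two standard estimates.
\begin{itemize}
\item If $\|F_x-F_y\|>\frac1{400}$, then $\|\hat F_x+\hat F_y\|\le2/(1+\gamma)$ for a constant $\gamma>0$. So both nodes are in the cap with probability at most $\bar\Phi((1+\gamma)t)\le e^{-\gamma t^2}p$. We choose $t=O(\sqrt g)$ to make this at most $p/(10\varrho)$.
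\item If $\hat F_x$ and $\hat F_y$ make an angle $\vartheta$, polar coordinates in their plane show that exactly one of $x,y$ is in the cap with probability at most $\vartheta e^{-t^2/2}/\pi=O(tp)\|F_x-F_y\|$.
\end{itemize}
Let $W_i$ be the part of $U_i$ in the cap if this part has at most $\frac32k$ nodes, and let $W_i=\varnothing$ otherwise. By the first estimate and Markov's inequality, a light pair has $x\in W_i$ with probability at least $\frac23p$. Thus $\E\sum_i|W_i|\ge p\Sigma/3$. By the second estimate,
$$
\E\,\partial(W_i)\le p\,\partial_B(U_i)+O(tp)\,\omega(U_i)=O(p)\,\cost(U_i).
$$
So for some $\kappa'=O(\kappa)$, the sets with $\partial(W_i)\le\kappa'|W_i|$ have expected total size at least $p\Sigma/6$. This total never exceeds $\Sigma$, so it reaches $p\Sigma/12$ w.h.p.\ in one of $O((\log n)/p)$ trials. We keep only those sets.

If one of them has at least $k/2$ nodes, return it. Otherwise start from $W=\varnothing$, and repeatedly add a set $W_i$ that has at least half of its nodes outside $W$. Stop when $|W|\ge k/2$ or when no such set remains. Then $|W|\le k$ and $\partial(W)\le2\kappa'|W|$. If no set remains, $W$ contains half of every $W_i$. Each node lies in $\hat O(1)$ of these sets, so in that case $|W|=\hat\Omega(p\Sigma)=\hat\Omega(k)$.
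\end{proof}

Lemmas~\ref{lem:B}, \ref{lem:loc} and~\ref{lem:caps} provide the oracle of Proposition~\ref{prop:MW}. This proves Theorem~\ref{th:small}.

\subsection{Final algorithm}\label{sec:final}
For $0<t\le k$, procedure ${\tt Cover}(k,t,\xi)$ starts with $W=\varnothing$. While $|W|<t$, it applies Theorem~\ref{th:small} to the graph with $W$ deleted and adds the returned set to $W$. It stops early if there is no target. It makes $\hat O(1)$ calls, and its output satisfies $|W|<t+\frac32k$ and $\partial(W)=O(\kappa)\alpha$. Moreover,
\begin{equation}\label{eq:cover}
\text{if }|W|<t,\text{ then }|U\setminus W|<\xi k\text{ for every }U\text{ with }|U|\le k\text{ and }\partial(U)\le\alpha.
\end{equation}

We return to the original graph. Let $S$ be an optimal set with $cn\le|S|\le n/2$. By trying powers of two, we may assume that $\OPT\le\alpha\le2\,\OPT$. Put $\xi_0=(\frac12-c)/20$.

\begin{lemma}\label{lem:coarse}
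In expected time $\tilde O(m)$ we can w.h.p.\ list $O(1)$ sets of cost $O(\sqrt{\log n})\alpha$ such that either one of them is $c$-balanced, or one of them, $U$, satisfies $|U|<cn$ and $|S\setminus U|\le\xi_0n$.
\end{lemma}
\begin{proof}
Start with the partition $\{V\}$. For each part $A$ with $|A|>\xi_0n$, run ${\tt Cover}(|A|/2,\xi_0|A|/2,\xi_0)$ on $G[A]$ with $g=1$. If $|W|\ge\xi_0|A|/2$, split $A$ into $W$ and $A\setminus W$ and treat both in the same way. Every part has at least $\xi_0^2n/2$ nodes, so there are $O(1)$ splits. We list all unions of final parts.

By~\eqref{eq:cover}, in a final part $A$ with $|A|>\xi_0n$, the smaller of $A\cap S$ and $A\setminus S$ has at most $\xi_0|A|$ nodes. Take the union of the large parts whose majority is in $S$. Its size is at most $n/2+\xi_0n\le(1-c)n$. Add the small parts one at a time. The size cannot jump over the interval $[cn,(1-c)n]$. So either some union is $c$-balanced, or the last union is the required set $U$.
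\end{proof}

The next procedure adds the missing nodes. Repeated calls to {\tt Cover} alone would accumulate their costs. However, if a call does not reach size $cn$, then the enlarged set is close to $S$, and a minimum cut resets the cost to $O(\alpha)$.

\begin{algorithm}[H]
\DontPrintSemicolon
set $\Delta=\xi_0n$\;
\While{$\Delta\ge1$}{
find $U'$ minimizing $\partial(U')+\frac\alpha\Delta|U'\triangle U|$ within a factor of 2\;
if $|U'|\ge cn$ or $8\Delta\le\theta n$ then return $U'$\;
let $t=cn-|U'|$; abort if $t>8\Delta$\;
let $W={\tt Cover}(8\Delta,t,\frac1{16})$ in the graph $G-U'$\;
if $|W|\ge t$ then return $U'\cup W$\;
set $U:=U'\cup W$ and $\Delta:=\Delta/2$}
\caption{${\tt Repair}(U)$. For Theorem~\ref{th:main}(a) we use $\theta=0$.}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For every $\alpha$, run {\tt Repair} from every set listed in Lemma~\ref{lem:coarse}. Among the listed and returned sets, output the cheapest one with the required balance. It suffices to analyze the run with the correct $\alpha$ and with the set $U$ of that lemma.

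We show that every iteration starts with $|U|<cn$ and $|S\setminus U|\le\Delta$. Since $|U|<|S|$, these conditions give $|S\triangle U|\le2\Delta$. So $S$ has value at most $3\alpha$ at line 3, which is a minimum $s$-$t$ cut problem. Hence
$$
\partial(U')\le6\alpha,\qquad|U'\triangle S|\le8\Delta,\qquad cn-8\Delta\le|U'|\le n/2+8\Delta\le(1-c)n.
$$
Thus a set returned at line 4 is $(c-\theta)$-balanced, and line 5 does not abort. A set returned at line 7 has size in $[cn,cn+12\Delta]$, so it is $c$-balanced. Its cost is $6\alpha+O(\kappa)\alpha$. If line 7 does not return, then~\eqref{eq:cover} applied to $S\setminus U'$ restores the two conditions for $\Delta/2$. They cannot hold with $\Delta<1$, so the procedure returns a set.

For (a), take $g=\max\{\lceil\ln\ln n\rceil,\lfloor\varepsilon(\ln n)/C\rfloor\}$ with a large constant $C$. Then $g=\Omega(\varepsilon\log n)$ and $g=O(\sqrt{\log n})$. So $\kappa=O((\log n)/\sqrt g)=O(\sqrt{(\log n)/\varepsilon})$, and $\hat O(m)=\tilde O(mn^\varepsilon)$.

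For (b), take $g=\lceil\ln(1/\theta)\rceil$. Every call at line 6 has $k=8\Delta>\theta n$. So $n'\le e^gk$ and $\kappa=\sqrt{g\log n}$.
\end{proof}

\section{Proof of Theorem~\ref{th:smooth}}\label{sec:smooth}
In this section all graph edges lie inside $B^+$. Put
$$
a_x=\tilde v_x/s,\qquad R=\lceil\sqrt{D+1}\rceil,\qquad\sigma=(\eta/12)^2,\qquad\lambda=32R/\sigma=O(\sqrt{\log n}).
$$
We look for $F$ with $\TV(F)\le\lambda J$. If we fail, duality gives a vector-valued flow. A random walk along this flow then travels too far for $d$ to be a metric.

\subsection{From smoothing to a vector flow}
A {\em vector flow} assigns to each edge vectors $\phi_{xy}=-\phi_{yx}\in\R^D$ with $\|\phi_{xy}\|\le c_{xy}$. Its net inflow at $x$ is $b_x=\sum_y\phi_{yx}$. The next lemma is proved in Appendix~\ref{app:solver}.

\begin{lemma}\label{lem:solver}
Given weights $\mu_x\in[n^{-O(1)},n^{O(1)}]$ and a constant $\delta>0$, in time $\tilde O(m)$ we can w.h.p.\ find a map $F$ and a vector flow with $\|b_x\|\le\mu_x$ for all $x$ such that
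$$
\Psi(F):=\TV(F)+\sum_x\mu_x\|F_x-a_x\|\ \le\ \sum_x\ip{b_x}{a_x}+\delta\sum_x\mu_x.
$$
\end{lemma}

Projecting $F$ to the unit ball does not increase $\Psi$. We call the lemma repeatedly, with $\delta=\eta/4$ and weights of total $2\lambda J/\eta$. Between calls we apply the scalar multiplicative weights update to $\mu$, with payoffs $\|F_x-a_x\|\in[0,2]$.

Suppose $\Psi(F)\le\lambda J$ in each of $O(\log n)$ rounds. Then in each round the $\mu$-weighted mean of $\|F_x-a_x\|$ is at most $\eta/2$. By the regret bound and convexity, the average of the maps $F$ is within $\eta$ of $a$ at every node, and its total variation is at most $\lambda J$. This is the desired map. The weights stay in a polynomial range because there are only $O(\log n)$ rounds.

Otherwise some round gives a vector flow with $\sum_x\ip{b_x}{a_x}\ge\lambda J/2$. With $M=\sum_x\|b_x\|$, it satisfies
\begin{equation}\label{eq:flow}
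\sum_x\ip{b_x}{a_x}\ge\eta M/4,\qquad\lambda J/2\le M\le2\lambda J/\eta.
\end{equation}
We now turn this flow into a feedback matrix.

\subsection{A bouncing walk}
Flow paths can have many edges. To simulate the walk quickly, we group the nodes into cells and let the walk cross a cell in one step.

\myparagraph{Cells.} Let $\zeta=\log^{-O(1)}n$ be a parameter fixed later. Call a tree edge $a$ {\em long} if $\ell_a>\zeta s^2/(8P^2)$. Since $N\bullet X=1$, the long edges have total weight at most $8P^2/(\zeta s^2)$.

We mark tree edges from the bottom up. Consider what can be reached from the lower end of $a$ by descending along unmarked edges. The {\em load} of $a$ is the sum of $\|b_x\|$ over the leaves $x\in B^+$ so reached, plus the total weight of the marked edges so reached. Mark $a$ if it is long or if its load exceeds $2c_a$. Each leaf and each marked edge counts towards the load of at most one marked edge. Hence the marked edges have total weight at most $16P^2/(\zeta s^2)+M$.

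A {\em cell} is the set of nodes of $B^+$ in one component of $H$ with the marked edges removed. By~\eqref{eq:sketch}, $d\le\zeta s^2$ inside a cell, and $d\le8s^2$ on $B^+$.

\myparagraph{Ports.} Each node $x$ has a {\em terminal port} with vector $b_x$. Each edge $xy$ between different cells has a port at $x$ with vector $\phi_{xy}$ and a port at $y$ with vector $\phi_{yx}$. Write $f_\pi$ for the vector of port $\pi$. The vectors at a node sum to its net inflow from within its cell. So for any cell $C$ and any real function $\rho$ on its nodes,
\begin{equation}\label{eq:ports}
\sum_{\pi\in C}f_\pi\,\rho(\pi)=\sum_{xy\subseteq C}\phi_{xy}\,(\rho(y)-\rho(x)).
\end{equation}
In particular, the vectors in a cell sum to zero. An edge between different cells crosses a marked tree edge. Together with $Ms^2\ge\log^{-O(1)}n$, this gives
\begin{equation}\label{eq:len}
\bar K:=\frac RM\sum_\pi\|f_\pi\|=\tilde O(1/\zeta).
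\end{equation}

\myparagraph{The walk.} For a {\em momentum} $u\in\R^D$, call $\pi$ an {\em exit} if $\ip{f_\pi}u>0$ and an {\em entry} if $\ip{f_\pi}u<0$. Its weight is $|\ip{f_\pi}u|$. The exits and the entries of a cell $C$ have the same total weight $w_C(u)$.

Let $\mathcal N$ be the standard Gaussian measure. The walk starts at the terminal port of a node $x$ with momentum $u$, where $(x,u)$ has the law
$$
\frac{\sqrt{2\pi}}M\,\big(-\ip{b_x}u\big)_+\,\mathcal N(du).
$$
In one {\em step}, it picks an exit of its current cell with probability proportional to the weight. If the exit belongs to an edge, the walk moves to the other port of that edge. If it is the terminal port of a node $y$, the walk stays at that port and reflects $u$ in the hyperplane orthogonal to $b_y$. In both cases it is now at an entry of the same weight as the exit. A {\em leg} is a sequence of steps up to and including the next reflection.

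\begin{lemma}\label{lem:walk}
{\rm(a)} Legs are finite almost surely, and the state after each leg has the initial law. The expected number of steps of a leg made in cell $C$ with momentum in $du$ is at most $\frac{\sqrt{2\pi}}Mw_C(u)\mathcal N(du)$.

{\rm(b)} A walk with a fixed number of legs, read backwards, is a Markov chain that picks an entry of the current cell with probability proportional to the weight.
\end{lemma}
\begin{proof}
(a) Fix $u$, and inject at each terminal entry a mass equal to its weight. Induction on the number of steps shows that the total mass passing through a port is at most its weight, and the total through a cell is at most $w_C(u)$. This gives the bound on the number of steps, and hence finiteness. All injected mass therefore leaves through terminal exits. Their total weight equals the injected mass, since $\sum_xb_x=0$. So each receives exactly its weight. Reflections preserve $\mathcal N$ and thus restore the initial law.

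(b) Up to normalization, the density of a trajectory is the Gaussian density of its momentum, times the weight of its first entry, times the product over all steps of (exit weight)$/w_C$. The Gaussian density does not change along the trajectory, and each exit has the weight of the next entry. So we may replace the first entry by the last exit, and the product by that of (entry weight)$/w_C$.
\end{proof}

By (a), one leg uses port $\pi$ as an exit at most $\|f_\pi\|/M$ times in expectation, and likewise as an entry. So $R$ legs take at most $\bar K$ steps in expectation.

Let $(z_j,u_j)$ be the state after $j$ legs. Independently of the walk, let $r$ equal $R$ with probability $\frac12$, and let it be uniform in $\{1,\ldots,R\}$ otherwise.

\begin{lemma}\label{lem:far}
$\E\,d(z_0,z_r)\ge\sigma s^2$.
\end{lemma}
\begin{proof}
We have $z_j=x$ with probability $\|b_x\|/M$. Given this, the component of $u_j$ along $-b_x$ has density $te^{-t^2/2}$ on $t>0$, with mean $\sqrt{\pi/2}$ and second moment 2. The other components are standard Gaussian. Hence $\E\|u_j\|^2=D+1$ and $\E\|u_{j-1}-u_j\|^2=8$. By~\eqref{eq:flow},
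$$
\E\ip{a_{z_j}}{u_{j-1}-u_j}=\frac{\sqrt{2\pi}}M\sum_x\ip{b_x}{a_x}\ge\eta/2.
$$
Sum this over $j$, and use $\E\ip{a_{z_0}}{u_0}=\E\ip{a_{z_R}}{u_R}$. With $\sigma_j^2=\E\|a_{z_j}-a_{z_0}\|^2$, we get
$$
R\eta/2\le\sum_{j=1}^R\E\ip{a_{z_j}-a_{z_0}}{u_{j-1}-u_j}+\E\ip{a_{z_R}-a_{z_0}}{u_R}\le\sqrt8\sum_{j=1}^R\sigma_j+R\sigma_R\le6R\,\E\sigma_r.
$$
Thus $\E\sigma_r^2\ge\sigma$, and the claim follows from~\eqref{eq:sketch}.
\end{proof}

\subsection{The feedback matrix}
Run the walk for $r$ legs or for $K=\lceil32\bar K/\sigma\rceil$ steps, whichever comes first. Step $i=0,1,\ldots$ starts at node $x_i$, picks an exit at node $y_i$ and ends at $x_{i+1}$. Put $z=x_0$. For each step, also draw an independent entry of the same cell for the same momentum, with probability proportional to the weight. Let $x_i'$ be its node.

Using the second sketch, estimate $\delta_i=d(z,x_i)-d(z,x_i')$ with error at most $\zeta s^2$. Define $\Theta=\sum_i\Theta_i$, where
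$$
\Theta_i=\begin{cases}L_{zx_{i+1}}-L_{zx_i}-L_{x_ix_i'}&\text{if the estimate is less than }-2\zeta s^2,\\ L_{zx_{i+1}}-L_{zx_i'}&\text{otherwise.}\end{cases}
$$
Let $A^*=M\,\E\Theta-2R\sum_{e\subseteq B^+}c_eL_e$.

\begin{lemma}\label{lem:valid}
$A^*$ is valid.
\end{lemma}
\begin{proof}
The quadratic forms of the matrices $L_{xy}$ at a 0/1 vector define a semimetric $\rho$. By the triangle inequality, in both cases the form of $\Theta_i$ is at most $\rho(z,y_i)-\rho(z,x_i')+\rho(y_i,x_{i+1})$. Condition on the walk before step $i$, and let $C$ and $u$ be the current cell and momentum. By~\eqref{eq:ports} applied to $\rho(z,\cdot)$, the conditional expectation is at most
$$
\frac1{w_C(u)}\Big(\sum_{xy\subseteq C}|\ip{\phi_{xy}}u|\,\rho(x,y)+\sum_{x\in C,\,y\notin C}\ip{\phi_{xy}}u_+\,\rho(x,y)\Big).
$$
Sum this nonnegative bound using Lemma~\ref{lem:walk}(a) and $\E|\ip{\phi_e}u|\le\sqrt{2/\pi}\,c_e$. The form of $\E\Theta$ is then at most $\frac{2R}M\sum_ec_e\rho(e)$.
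\end{proof}

\begin{lemma}\label{lem:viol}
For a suitable $\zeta=\log^{-O(1)}n$, we have $A^*\bullet X\ge\sigma Ms^2/4$.
\end{lemma}
\begin{proof}
Let $\chi=3\zeta s^2$, and let $[t]$ denote $t$ clipped to the interval $[-\chi,\chi]$. We claim that
$$
\Theta_i\bullet X\ge d(z,x_{i+1})-d(z,x_i)+[\delta_i].
$$
In the first case of the definition, $[\delta_i]\le-\zeta s^2\le-d(x_i,x_i')$. In the second, $\delta_i\ge-\chi$, so $[\delta_i]\le\delta_i$.

The differences telescope to the distance between the ends of the walk. The limit of $K$ steps cuts the walk short with probability at most $\sigma/32$. By Lemma~\ref{lem:far}, this distance has expectation at least $\frac34\sigma s^2$.

To bound $\sum_i[\delta_i]$, condition on $r$ and consider all $r$ legs, including any steps beyond the limit. For a fixed $y\in B^+$, let $S_j(y)$ be the sum of $[d(y,x_i)-d(y,x_i')]$ over the last $j$ steps. By Lemma~\ref{lem:walk}(b), when the walk is read backwards, $x_i$ and $x_i'$ are conditionally independent with the same law. So the increments of $S_j(y)$ are conditionally symmetric and bounded by $\chi$. For each $t>0$, both processes $\exp(\pm tS_j(y)-t^2\chi^2j/2)$ are therefore supermartingales. Ville's maximal inequality and a union bound over $y$ and the sign give
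$$
\E\max_{y,j}|S_j(y)|\le\frac{1+\ln(2n)}t+\frac{t\chi^2\bar K}2.
$$
For the best $t$ this is $O(\chi\sqrt{\bar K\log n})$, which is $\tilde O(\sqrt\zeta)\,s^2$ by~\eqref{eq:len}. Choose $\zeta$ to make it at most $\sigma s^2/8$.

The sum $\sum_i[\delta_i]$ is a difference of two values $S_j(z)$. Hence $\E\Theta\bullet X\ge\sigma s^2/2$. By~\eqref{eq:flow} and the choice of $\lambda$,
$$
A^*\bullet X\ge\sigma Ms^2/2-4RJs^2\ge\sigma Ms^2/4.\qedhere
$$
\end{proof}

It remains to bound the width and to approximate $\E\Theta$ by sampling. Let
$$
\Xi=\sum_i\big(L_{x_iy_i}+L_{x_i'y_i}+L_{y_ix_{i+1}}\big).
$$
This is the Laplacian of a connected graph with at most $3K$ edges that contains all nodes occurring in $\Theta$. Hence $\pm\Theta\preceq9K^2\Xi$.

We claim that $M\,\E\Xi$ has weight $O(R)c_a$ across each $V_a$. The pairs $y_ix_{i+1}$ give each edge $e$ weight at most $2Rc_e$. The other pairs lie inside cells, so only an unmarked tree edge $a$ can separate them. A separated pair has a port below $a$, in the cell whose component contains $a$. Such a port is a terminal port, or its edge leaves $V_a$, or its edge crosses a marked tree edge counted in the load of $a$. So these ports have $\sum\|f_\pi\|\le3c_a$. In expectation, each port occurs at most $R\|f_\pi\|/M$ times in each of the roles $x_i,x_i',y_i$. The claim follows, and so $M\,\E\Xi\preceq\tilde O(1)N$.

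We also have $M\Xi\preceq\tilde O(n)N$ for every walk, by~\eqref{eq:N} and $M=\tilde O(n)$. Apply the matrix Bernstein inequality~\cite{Tropp} to the positive semidefinite matrices $M(\Theta+9K^2\Xi)$ and $9K^2M\Xi$, conjugated by $N^{-1/2}$. Put $\delta=\sigma Ms^2/16\ge\log^{-O(1)}n$. W.h.p.\ the average $\bar\Theta$ over $\tilde O(n)$ independent walks satisfies $\pm M(\bar\Theta-\E\Theta)\preceq\delta'N$, where $\delta'=\min\{\delta,1\}$. Then
$$
A=M\bar\Theta-2R\sum_{e\subseteq B^+}c_eL_e-\delta'N
$$
satisfies $A^*-2\delta'N\preceq A\preceq A^*$. By Lemmas~\ref{lem:valid} and~\ref{lem:viol}, it is a feedback matrix.

Finally, exits and entries are drawn by rejection. Propose a port of the cell with probability proportional to $\|f_\pi\|$. If it has the right sign, accept it with probability $|\ip{f_\pi}u|/(\|f_\pi\|\|u\|)$. A draw takes $\|u\|\sum_{\pi\in C}\|f_\pi\|/w_C(u)$ proposals in expectation. By Lemma~\ref{lem:walk}(a), a whole walk takes $O(\sqrt D\,\bar K)=\tilde O(1)$ proposals in expectation. This completes the proof of Theorem~\ref{th:smooth}.

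\appendix
\section{Proof of Proposition~\ref{prop:MW}}\label{app:MW}
Use one coordinate for each tree edge $a$, equal to $\sqrt{c_a}$ times the difference across $a$. Let $\mathbf T$ map these coordinates to node values, with value 0 at $o$. Then $\mathbf T^TN\mathbf T$ is the identity, and both $\mathbf T$ and $\mathbf T^T$ are applied in time $O(n)$.

Scale the feedback matrices so that $A\bullet X\ge1$ and $\pm A\preceq\rho N$, with $\rho=\hat O(1)$. Put $\tilde A_t=\mathbf T^TA_t\mathbf T$. In round $t$, give the oracle $X=\mathbf TY_t\mathbf T^T$, where $Y_t$ is $\exp\big(-\frac1{4\rho^2}\sum_{t'<t}\tilde A_{t'}\big)$ divided by its trace. After $T$ rounds, the regret bound of~\cite{AK} gives
$$
\lambda_{\min}\Big(\sum_t\tilde A_t\Big)\ge\sum_t\tilde A_t\bullet Y_t-T/4-O(\rho^2\log n).
$$
For a suitable $T=O(\rho^2\log n)$ the right side is positive. So if the oracle never returns a set, then $\sum_tA_t\succ0$. All the $A_t$ are valid, so no target exists.

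The matrix in the exponent has norm $\hat O(1)$. A Taylor polynomial of degree $\hat O(1)$ therefore approximates the square root of the exponential with relative error $1/n$ on the whole spectrum. Apply this polynomial, followed by $\mathbf T$, to $O(\gamma^{-2}\log n)$ Gaussian vectors. By the Johnson-Lindenstrauss lemma, w.h.p.\ this gives the trace and all distances $d(x,y)$ within a factor $1\pm\gamma$. A small constant $\gamma$ and a rescaling give~\eqref{eq:sketch}. Taking $\gamma=\log^{-O(1)}n$ gives the second sketch. The total time is $\hat O(m)$.

\section{Proof of Lemma~\ref{lem:solver}}\label{app:solver}
We use a congestion approximator in the manner of Sherman~\cite{Sherman13}. Add to $G[B^+]$ a node $o'$, and an edge $e=(x,o')$ of weight $\mu_x$ for each $x$. Put $a_e=a_x$ on these edges and $a_e=0$ on the others, which we orient arbitrarily. Let $\nabla_eF$ be the value at the tail minus the value at the head, and let $\Sigma=\sum_x\mu_x$. After translating $F$ so that $F_{o'}=0$,
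$$
\Psi(F)=\max_{\|\phi_e\|\le c_e}\sum_e\ip{\phi_e}{a_e-\nabla_eF}.
$$

Compute the tree of Theorem~\ref{th:peng} for this graph, and put $\Upsilon=4P\sqrt D\,\Sigma$. For each of its clusters $S=V_a$, each basis vector $\mathbf e_i$ and each sign, take the map $\pm\Upsilon\,\mathbf 1_S\mathbf e_i/c_a$ as an expert. Run scalar multiplicative weights. In each round, $F$ is the weighted average of the experts and $\phi$ attains the maximum above. Expert $F'$ receives the payoff $\sum_e\ip{\phi_e}{\nabla_eF'}\in[-\Upsilon,\Upsilon]$. After $\tilde O(1)$ rounds, the averages $\bar F$ and $\bar\phi$ satisfy
$$
\Psi(\bar F)\le\sum_e\ip{\bar\phi_e}{a_e}-\Upsilon\chi+\delta\Sigma.
$$
Here $\chi$ is the smallest number such that, in every coordinate, the net flow of $\bar\phi$ out of each $V_a$ has absolute value at most $\chi c_a$.

By Theorem~\ref{th:peng}(a) and the maxflow-mincut theorem, the imbalance of each coordinate can be cancelled by a flow of congestion $P\chi$. Theorem~\ref{th:peng}(b) finds one of congestion $2P\chi$. Add these flows to $\bar\phi$ and divide by $1+\chi'$, where $\chi'=2P\sqrt D\,\chi$. The result is a circulation $\phi$ with $\|\phi_e\|\le c_e$ and $\|\phi_e-\bar\phi_e\|\le2\chi'c_e$. The sum $\sum_e\ip{\phi_e}{a_e}$ changes by at most $2\chi'\Sigma=\Upsilon\chi$. The restriction of $\phi$ to $G[B^+]$ has $b_x=\phi_{xo'}$, so it is the required flow.

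\end{document}
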